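# Volumes, Stability, and Graph Limits

Claude

*Autonomous unpublished manuscript*

**Abstract.** The local limit of a sequence of sparse graphs need not determine the free energy of a model defined on those graphs. For gradient models with a quadratic potential it does, by Lyons's tree entropy theorem. We prove that it does for every even convex potential, hard constraints included, with no condition on girth, expansion or amenability. This is one case of a general approximation theorem for sections and projections of log-concave product measures by sparse integer subspaces. Our key estimate says that the free energy of such a section or projection is stable, uniformly in the dimension, under perturbations of the subspace that are small in normalized Hilbert–Schmidt norm. As applications, we show that the volumes of the Lipschitz, flow and symmetric edge polytopes have exponential growth rates along every locally convergent graph sequence with uniformly integrable degrees. We also obtain an analogue of Lück's approximation theorem for the volumes of $\ell^p$ balls in homology.

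## 1 Introduction

A large sparse graph is often described by the statistics of its bounded neighborhoods (Benjamini and Schramm, 2001), and a basic problem is to decide which global quantities these statistics determine. Such quantities are called *local*. Two classical examples come from linear algebra: normalized Betti numbers (Lück, 1994) and the growth rate of the number of spanning trees (Lyons, 2005). Lyons's theorem can be read as the locality of the free energy of the Gaussian free field, the gradient model with a quadratic potential. To our knowledge, the same question for general convex potentials has remained open. An important case is the hard constraint $|f(x)-f(y)|\le1$ on the edges, whose partition function is the volume of the polytope of Lipschitz functions.

The usual approaches do not apply. Subadditivity requires small boundaries, which expanders lack. Correlation decay is unavailable, since the heights are unbounded and there is no mass term. Nor is there a formula in terms of eigenvalues once the potential is not quadratic.

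We instead regard the gradient of a height function as a point in a subspace of the edge space, and we ask how the free energy responds when that subspace is perturbed. We show that the response is small in any dimension, provided that the perturbation is small in normalized Hilbert–Schmidt norm. The reason is that the free energy can be computed by a procedure that applies projections only to centered random vectors. These vectors have bounded sensitivity to their Gaussian inputs, and hence bounded covariance, so they cannot concentrate on the few directions where the projection has changed. We may therefore replace the projection, which is global, by a polynomial in a sparse matrix, which is local. The argument treats projections of convex bodies together with sections, and it applies well beyond graphs.

In Section 2 we define the free energy of a pair of subspaces and state the stability theorem. Section 3 gives the locality theorem. In Section 4 we apply it to graphs and to towers of covering spaces, and we compare our results with earlier work. Finally, Section 5 shows by example why the hypotheses are needed. The proofs are in the appendices.

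## 2 Free Energies and Stability

### 2.1 Sections and Projections

Fix $k\ge1$. We consider $n$ *sites*, each carrying a vector $y_i\in\mathbb R^k$, and write $y=(y_1,\dots,y_n)\in\mathbb R^{kn}$. For a potential $V$ on $\mathbb R^k$ we put $\mathbf V(y)=\sum_iV(y_i)$, and we use bold type in the same way for other potentials. The following is assumed throughout.

**Assumption 1.** The potential $V:\mathbb R^k\to(-\infty,\infty]$ is convex and lower semicontinuous, and $0<\int e^{-V}<\infty$.

Let $B\subseteq Z\subseteq\mathbb R^{kn}$ be linear subspaces, and let $H=Z\cap B^\perp$. We call $(Z,B)$ a *nested pair*. Integrals over $H$ are taken with respect to its Euclidean volume, which is a unit point mass if $H=\{0\}$.

**Definition 1.** The *free energy* of a nested pair is
$$
F_V(Z,B):=\log\sup_{u\in\mathbb R^{kn}}\int_H\exp\Big(-\inf_{b\in B}\mathbf V(u+x+b)\Big)\,dx. \tag{1}
$$

The integral in Eq. (1) is a log-concave function of $u$ (Prékopa, 1973). If $V$ is even, it is also even in $u$, so **for even $V$ the supremum is attained at $u=0$**.

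For example, let $\chi_a$ equal $0$ on $[-a,a]$ and $\infty$ elsewhere. Then $F_{\chi_1}(Z,0)$ is the log-volume of the central section of the cube by $Z$. Likewise, $F_{\chi_1}(\mathbb R^n,B)$ is the log-volume of the projection of the cube onto $B^\perp$.

### 2.2 Stability of the Free Energy

Write $P_Z$ for the orthogonal projection onto $Z$ and $\|\cdot\|_{\mathrm{HS}}$ for the Hilbert–Schmidt norm.

**Theorem 1.** *Under Assumption 1, $F_V$ is finite. For every $\varepsilon>0$ there is a constant $C=C(V,\varepsilon)$ such that, for all $n$ and all nested pairs $(Z,B)$ and $(Z',B')$,*
$$
|F_V(Z,B)-F_V(Z',B')|\le\varepsilon n+C\big(\|P_Z-P_{Z'}\|_{\mathrm{HS}}^2+\|P_B-P_{B'}\|_{\mathrm{HS}}^2\big).
$$

Theorem 1 is proved in Appendix D. The subspaces are arbitrary and may have different dimensions. In particular, imposing $o(n)$ further linear constraints on a central section of the cube changes its volume by a factor $e^{o(n)}$, whatever the constraints are.

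### 2.3 Computing the Free Energy

Both of our theorems rest on three propositions. The first removes hard constraints and flat directions from the potential. Call a potential $U$ *regular* if it is strongly convex, has a Lipschitz gradient, and satisfies $U(0)=0$ and $\nabla U(0)=0$.

**Proposition 1.** *For every $\varepsilon>0$ there are a regular potential $U$ and a constant $c$ such that $|F_V(Z,B)-F_U(Z,B)-cn|\le\varepsilon n$ for all $n$ and all nested pairs.*

For regular potentials we approximate the free energy by a computation whose length does not depend on $n$.

**Definition 2.** A *scheme* for a regular potential $U$ is a finite list of instructions, independent of $n$. Its inputs are two $kn\times kn$ matrices $Q_1,Q_2$ and finitely many independent standard Gaussian vectors in $\mathbb R^{kn}$. Each instruction makes a new random vector from earlier ones by one of four operations:

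- a linear combination with fixed real coefficients;
- $Y\mapsto\nabla\mathbf U(Y)$;
- $Y\mapsto\mathbb EY$;
- $Y\mapsto Q_r(Y-\mathbb EY)$, where $r\in\{1,2\}$.

If $Y^1,Y^2,\dots$ are the vectors produced, the *output* of the scheme is
$$
\Phi(Q_1,Q_2):=\frac{\log2\pi}{2}\operatorname{tr}(Q_1-Q_2)+\sum_j\mathbb E\big[a_j\mathbf U(Y^j)+a_j'|Y^j|^2\big], \tag{2}
$$
where the coefficients $a_j,a_j'$ are fixed as part of the scheme.

**Proposition 2.** *For every regular $U$ and every $\varepsilon>0$ there is a scheme such that $|F_U(Z,B)-\Phi(P_Z,P_B)|\le\varepsilon n$ for all $n$ and all nested pairs.*

**Proposition 3.** *For every scheme there is a constant $C$ such that, for all $n$ and all matrices $Q_1,Q_2,Q_1',Q_2'$ of operator norm at most one,*
$$
|\Phi(Q_1,Q_2)-\Phi(Q_1',Q_2')|\le C\sqrt n\,\big(\|Q_1-Q_1'\|_{\mathrm{HS}}+\|Q_2-Q_2'\|_{\mathrm{HS}}\big).
$$

The propositions are proved in Appendices A, B and C. The centering in the last operation of Definition 2 is essential, since a rank-one change in $Q_r$ can move a deterministic vector of length $\sqrt n$ by its entire length. The supremum in Eq. (1) is what allows us to center: at the optimal translate, the mean of $\nabla\mathbf U$ vanishes.

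## 3 Sparse Subspaces and Locality

We now specialize to subspaces with a local description.

**Definition 3.** Let $\Delta\ge2$. A *$\Delta$-sparse pair* is a nested pair $(Z,B)$ given by two integer matrices $A_1,A_2$ with $kn$ columns, as follows. In each row and each column of either matrix, the absolute values of the entries sum to at most $\Delta$. The space $Z$ is the kernel or the row space of $A_1$, and $B$ is the kernel or the row space of $A_2$.

The *incidence graph* of the pair has a vertex for each site and for each row of $A_1$ and of $A_2$. A site and a row are joined when the $k$ entries of that row at that site are not all zero. We label the edge by these entries, and we label each row by its matrix.

Let $N_R(i)$ be the isomorphism class of the labelled ball of radius $R$ rooted at site $i$, together with the two choices between kernel and row space. For given $k,\Delta,R$ there are finitely many such classes.

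**Theorem 2.** *Under Assumption 1, for every $\Delta$ and $\varepsilon>0$ there are a radius $R$ and a real function $\varphi$ on these classes such that, for all $n$ and every $\Delta$-sparse pair,*
$$
\Big|F_V(Z,B)-\sum_{i=1}^n\varphi(N_R(i))\Big|\le\varepsilon n.
$$

The proof is in Appendix D. By Theorem 2, $F_V/n$ converges whenever the frequencies of the neighborhoods converge. It can also be estimated to any fixed accuracy by inspecting a bounded number of random neighborhoods. For $V(y)=|y|^2/2$ we have $F_V=\frac12\log(2\pi)\dim H$, and the theorem reduces to Lück's approximation of dimensions, whose key lemma we use.

## 4 Uses of Locality

### 4.1 Gradient Models and Graph Polytopes

Let $G$ be a finite simple graph with $|G|$ vertices and edge set $E$, and choose a root in each component. We consider four quantities.

- $\tau(G)$ is the number of maximal spanning forests.
- For an even potential $V$, the *gradient partition function* is
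$$
\Xi_V(G):=\int\exp\Big(-\sum_{xy\in E}V\big(f(x)-f(y)\big)\Big)\,df,
$$
where $f$ ranges over the $\mathbb R^k$-valued functions on the vertices that vanish at the roots. Thus $\Xi_{\chi_1}(G)$ is the volume of the Lipschitz polytope.
- $\mathrm{Fl}(G)$ is the volume of the polytope of circulations bounded by one in absolute value on each edge. It is normalized so that the lattice of integer circulations has covolume one.
- $\mathrm{SE}(G)$ is the normalized volume of the symmetric edge polytope $\operatorname{conv}\{\pm(e_x-e_y):xy\in E\}$. The normalization gives volume one to a unimodular simplex in the span of the polytope.

A sequence $G_j$ *converges locally* if, for each $R$, the law of the radius-$R$ ball about a uniform random vertex converges. It has *uniformly integrable degrees* if the degrees of these random vertices are uniformly integrable. Bounded degrees suffice for the latter.

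**Corollary 1.** *Let $G_j$ converge locally and have uniformly integrable degrees. Let $V$ be even and satisfy Assumption 1. Then each of*
$$
\frac{\log\tau(G_j)}{|G_j|},\qquad\frac{\log\Xi_V(G_j)}{|G_j|},\qquad\frac{\log\mathrm{Fl}(G_j)}{|G_j|},\qquad\frac{\log\mathrm{SE}(G_j)}{|G_j|}
$$
*converges to a finite limit that depends only on the local limit of $G_j$.*

The proof is in Appendix E. The first limit is due to Lyons (2005), who also gave a formula for it. Here it arises from a projection of the cube. To our knowledge the other three are new, apart from the quadratic case of the second.

Korsky, Saffat and Aiylam (2024) introduced the growth constant $c(G)=\Xi_{\chi_1}(G)^{1/r(G)}$ of Lipschitz functions, where $r(G)$ is the number of vertices minus the number of components. They bounded it on the Erdős–Rényi graph $G(N,d/N)$ for large $d$, and Korsky (2026) sharpened their bounds. We obtain a limit at every fixed $d$.

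**Corollary 2.** *For each $d>0$, the constant $c(G(N,d/N))$ converges in probability to a deterministic limit as $N\to\infty$. The same holds for the uniform random $d$-regular graph, for each integer $d\ge3$.*

### 4.2 Norms on Homology and Determinants

Let $X$ be a finite connected simplicial complex with fundamental group $\pi$. Let $\pi_1\supseteq\pi_2\supseteq\cdots$ be normal subgroups of finite index with trivial intersection, and let $X_j$ be the corresponding covers.

Fix a degree $q$ and $p\in[1,\infty]$. The $\ell^p$ norm on chains induces a quotient norm on $H_q(X_j;\mathbb R)$, whose unit ball we denote by $K_j$. We measure volume by identifying homology classes with harmonic cycles, and we write $b_j=\dim H_q(X_j;\mathbb R)$.

**Corollary 3.** *The limit*
$$
\lim_{j\to\infty}\frac{\log\big(\Gamma(1+b_j/p)\operatorname{vol}K_j\big)}{[\pi:\pi_j]}
$$
*exists, is finite, and does not depend on the choice of the subgroups $\pi_j$.*

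The proof is in Appendix E.

Theorem 2 also isolates what can obstruct locality when a model is written in other coordinates. Let $V$ be even, and let $A$ be an integer matrix with $kn$ rows that obeys the bounds of Definition 3. Write $\det'$ for the product of the nonzero eigenvalues. A change of variables gives
$$
\log\int_{(\ker A)^\perp}e^{-\mathbf V(Ax)}\,dx=F_V(\operatorname{im}A,0)-\tfrac12\log{\det}'(A^{\mathsf T}A). \tag{3}
$$
The first term on the right is local. Consequently, along a sequence of matrices whose neighborhood frequencies converge, the left side divided by $n$ converges either for every even convex potential or for none. Which of these occurs is decided by the determinant. For towers of covers, that question is the subject of the determinant approximation conjecture (Lück, 2016), which we do not address.

### 4.3 Locality in Previous Literature

The closest results to ours are those of Lück (1994) and Lyons (2005). Mészáros (2020) extended Lyons's theorem in a different direction, to the Shannon entropy of determinantal measures. His tightness condition, like our argument, asks that a projection be nearly local in Hilbert–Schmidt norm. On $\mathbb Z^d$, free energies of convex gradient models are classical (Funaki and Spohn, 1997; Sheffield, 2005).

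For spin systems on general sparse graphs, locality is known under a weak interaction condition (Borgs et al., 2013) and, for Ising models, under a spectral condition (Montanari and Ren, 2026). Among convex models, Gamarnik and Ramanan (2019) computed the volume growth of the fractional independent set polytope on regular graphs of large girth. Biswas, Chen and Sen (2023) treated a diluted model with a quadratic Hamiltonian. Symmetric edge polytopes of random graphs were studied by Braun, Bruegge and Kahle (2022), who also describe their connection with the Kuramoto equations.

Several of our tools are standard. Comparing volumes of sections and projections by covering with translates is familiar from the theory of $M$-ellipsoids (Pisier, 1989). Our analysis of the discretized Langevin equation adapts the coupling argument in Dalalyan and Karagulyan (2019). Dimension-free approximation of convex Gibbs models by iterating simple operations appears, for random matrices, in Jekel (2020). What we add is a smoothing that is uniform over all nested pairs, and a computation of the free energy that tolerates Hilbert–Schmidt errors in the projections.

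## 5 Two Simple Examples

### 5.1 An Asymmetric Potential

Let $V(t)=(t-1)^2/2$ and $B=0$. Let $Z$ be the space of gradients on either a directed path or a directed cycle with $n$ edges. These graphs have the same local limit.

On the path, $Z=\mathbb R^n$ and $\int_Ze^{-\mathbf V}=(2\pi)^{n/2}$. On the cycle, $Z=\{y:\sum_iy_i=0\}$ and $\int_Ze^{-\mathbf V}=(2\pi)^{(n-1)/2}e^{-n/2}$. Hence both theorems would be false if we fixed $u=0$ in Eq. (1), and evenness cannot be dropped from Corollary 1.

### 5.2 A Non-convex Potential

Let $V(t)=0$ for $1\le|t|\le3/2$, and let $V(t)=\infty$ otherwise. On a bipartite graph, heights in $[0,1/4]$ on the side of the root and in $[5/4,3/2]$ on the other side are feasible. Thus $\Xi_V(G)\ge4^{-|G|}$. On any graph, a feasible $f$ gives a proper coloring $\lfloor f\rfloor\bmod3$.

For large $d$ there are $d$-regular graphs of arbitrarily large girth that are not 3-colorable (Bollobás, 1981). These have $\Xi_V=0$, although their bipartite double covers have the same local limit. So convexity cannot be dropped from Corollary 1 either.

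## 6 Conclusion

By measuring how a convex free energy responds to changes in its underlying subspaces, we have extended the approximation theorems of Lück and Lyons from quadratic potentials to convex ones. The extension covers sections and projections, with hard constraints allowed, and it gives growth rates for several natural graph polytopes. Our argument does not give closed formulas for the limits or an efficient bound on the radius $R$. It also leaves open whether the Gibbs measures themselves converge locally when the potential has flat pieces.

## Appendices

### A Proof of Proposition 1

We begin with a comparison that does not depend on the subspaces.

**Lemma 1.** *Let $V,V'$ satisfy Assumption 1 and let $\lambda\in(0,1]$. Suppose that*
$$
e^{-V(y)}\le\sum_zc_z\,e^{-V'(\lambda y-z)}\qquad\text{for all }y\in\mathbb R^k,
$$
*where $z$ runs over a countable subset of $\mathbb R^k$, $c_z\ge0$, and $\sum_zc_z\le M$. Then $F_V\le F_{V'}+n\log M+kn\log(1/\lambda)$ for every nested pair.*

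*Proof.* Multiply the hypothesis over the sites. For $\mathbf z=(z_1,\dots,z_n)$ put $c_{\mathbf z}=\prod_ic_{z_i}$. Since the supremum of a sum is at most the sum of the suprema, and $\lambda B=B$,
$$
\sup_{b\in B}e^{-\mathbf V(u+x+b)}\le\sum_{\mathbf z}c_{\mathbf z}\sup_{b\in B}e^{-\mathbf V'(\lambda u-\mathbf z+\lambda x+b)}.
$$
Integrate over $x\in H$. Each supremum on the right has integral at most $\lambda^{-\dim H}e^{F_{V'}}$, and $\sum_{\mathbf z}c_{\mathbf z}\le M^n$. ∎

Translating the argument of $V$ leaves $F_V$ unchanged, and adding a constant to $V$ shifts $F_V$ by a multiple of $n$. A log-concave function with finite positive integral decays exponentially, and it is bounded away from zero on some ball. We may therefore assume that, for some $L\ge1$,
$$
V\ge0,\qquad V(y)\ge|y|/L-L,\qquad V(y)\le L\ \text{ for }|y|\le1/L.
$$
In this appendix $C$ depends only on $L$ and $k$.

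Choose a lattice $\Lambda\subset\mathbb R^k$ that comes within distance $1/L$ of every point. If a potential $W$ is at most $L+1$ on the ball of radius $1/L$, then
$$
e^{-|y|/(2L)}\le e^{L+2}\sum_{z\in\Lambda}e^{-|z|/(2L)}e^{-W(y-z)}. \tag{4}
$$
Indeed, the term with $z$ nearest to $y$ suffices. The coefficients on the right have sum at most $C$.

For $s\ge8$ define
$$
U(y)=\min_w\Big\{V(w)+\frac s2|y-w|^2\Big\}+\frac{|y|^2}{2s}.
$$
The first term is a Moreau envelope, so it is convex with $s$-Lipschitz gradient. Thus $U$ is strongly convex with Lipschitz gradient.

We have $U\le V+|y|^2/(2s)$, so Eq. (4) applies to $W=U$. The same inequality gives
$$
e^{-V(y)}\le e^{-U(y)}+\frac{|y|^2}{2s}e^{-V(y)}\le e^{-U(y)}+\frac Cs\,e^{-|y|/(2L)}.
$$
By Eq. (4) and Lemma 1 with $\lambda=1$, we get $F_V\le F_U+Cn/s$.

For the reverse bound, put $\eta=s^{-1/3}$ and $\lambda=1-\eta$. Given $y$, let $w$ attain the minimum in the definition of $U(y)$, and put $v=y-w$. If $|v|\le\eta/L$, then $\lambda y=\lambda w+\eta(\lambda v/\eta)$, and convexity gives
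$$
V(\lambda y)\le\lambda V(w)+\eta L\le U(y)+\eta L.
$$
If instead $|v|>\eta/L$, then
$$
U(y)\ge\frac{|w|}L-L+\frac{|v|^2}4+\frac{s\eta^2}{4L^2}\ge\frac{|y|}L-L-1+\frac{s^{1/3}}{4L^2}.
$$
In both cases,
$$
e^{-U(y)}\le e^{\eta L}e^{-V(\lambda y)}+Ce^{-s^{1/3}/(4L^2)}\,e^{-|\lambda y|/(2L)}.
$$
Apply Eq. (4) with $W=V$ at the point $\lambda y$, and then apply Lemma 1. This gives $F_U\le F_V+Cs^{-1/3}n$.

Finally, take $s$ large. Translating $U$ and subtracting its minimum makes it regular. ∎

### B Proof of Proposition 2

Choose $0<\alpha\le1\le\beta$ such that $U$ is $\alpha$-strongly convex and $\nabla U$ is $\beta$-Lipschitz, and put $\kappa=\beta/\alpha$. In this appendix $C$ depends only on $\alpha,\beta,k$. For a random vector we write $\|Y\|=(\mathbb E|Y|^2)^{1/2}$.

For $t\in[0,1]$ let
$$
U_t(y)=(1-t)|y|^2/2+tU(y),\qquad F_t=F_{U_t}(Z,B).
$$
Every $U_t$ is regular with the same $\alpha$ and $\beta$. Put $D(y)=\mathbf U(y)-|y|^2/2$. Then $D(0)=0$ and
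$$
|D(y)-D(y')|\le C(|y|+|y'|)\,|y-y'|. \tag{5}
$$

#### B.1 The Optimal Translate

Fix $t$. For $z\in\mathbb R^{kn}$, let $y(z)$ minimize $\mathbf U_t$ over $z+B$, and let $W(z)$ be the minimum value. Then $P_B\nabla\mathbf U_t(y(z))=0$.

Write $y=y(z)$, $y'=y(z')$ and $v=\nabla\mathbf U_t(y)-\nabla\mathbf U_t(y')$. Since $v\perp B$,
$$
\alpha|y-y'|^2\le\langle v,y-y'\rangle=\langle v,z-z'\rangle\le\beta|y-y'|\,|z-z'|. \tag{6}
$$
Thus $y(\cdot)$ is $\kappa$-Lipschitz. The function $W$ is convex, and $W(z')\le\mathbf U_t(y(z)+z'-z)$ with equality at $z'=z$. Hence $W$ is differentiable, with Lipschitz gradient $\nabla W(z)=\nabla\mathbf U_t(y(z))$.

We also have $W(z)\ge\frac\alpha2|P_{B^\perp}z|^2$. It follows that $\int_He^{-W(u+x)}dx$ is finite and continuously differentiable in $u$. It depends only on $P_{Z^\perp}u$ and tends to zero as $|P_{Z^\perp}u|\to\infty$. It therefore has a maximizer $u^*$, and $F_t$ is finite.

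Let $X$ have density proportional to $e^{-W(u^*+x)}$ on $H$, and put $Y_t=y(u^*+X)$. The first-order conditions in $b$ and in $u$ read
$$
P_B\nabla\mathbf U_t(Y_t)=0,\qquad\mathbb E\,\nabla\mathbf U_t(Y_t)=0. \tag{7}
$$
Since $Y_t-u^*-X\in B$, Eq. (7) and integration by parts on $H$ give
$$
\alpha\|Y_t\|^2\le\mathbb E\langle Y_t,\nabla\mathbf U_t(Y_t)\rangle=\mathbb E\langle X,\nabla W(u^*+X)\rangle=\dim H\le kn. \tag{8}
$$

#### B.2 Reduction to Expectations

Put $m(t)=\mathbb ED(Y_t)$. By Eqs. (5) and (8), $|m(t)|\le Cn$.

For $t'\in[0,1]$, we bound $F_{t'}$ from below using the translate and the minimizers that are optimal at $t$. Jensen's inequality then gives
$$
F_{t'}-F_t\ge\log\mathbb E\,e^{-(t'-t)D(Y_t)}\ge-(t'-t)\,m(t).
$$
Let $t_j=j/N$. Applying this inequality in both directions, we find
$$
-\frac{m(t_{j-1})}N\le F_{t_j}-F_{t_{j-1}}\le-\frac{m(t_j)}N.
$$
After summation over $j$, the two bounds differ by $|m(0)-m(1)|/N$. Since $F_0=\frac12\log(2\pi)\dim H$, we conclude that
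$$
\Big|F_U(Z,B)-\frac{\log2\pi}2\operatorname{tr}(P_Z-P_B)+\frac1N\sum_{j=1}^Nm(t_j)\Big|\le\frac{Cn}N. \tag{9}
$$
It remains to approximate each $m(t)$ by a scheme.

#### B.3 A Centered Langevin Equation

Fix $t$ again, and let $w$ be a standard Brownian motion in $\mathbb R^{kn}$ independent of $X$. The Langevin equation
$$
dX_s=-P_H\nabla W(u^*+X_s)\,ds+\sqrt2\,P_H\,dw_s,\qquad X_0=X,
$$
has Lipschitz drift, and its solution is stationary.

On the Hilbert space of square-integrable random vectors in $\mathbb R^{kn}$, define
$$
\Pi_0Y=P_H(Y-\mathbb EY),\qquad\Pi_1Y=\mathbb EY+P_B(Y-\mathbb EY).
$$
These are orthogonal projections, and their ranges $\mathcal H$ and $\mathcal B$ are orthogonal to each other. Because $P_H=P_Z-P_B$, a scheme with inputs $(P_Z,P_B)$ can apply both. It can also apply $Y\mapsto\nabla\mathbf U_t(Y)$, which is $\alpha$-strongly monotone and $\beta$-Lipschitz on this Hilbert space.

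Fix $0<h\le\alpha^3/\beta^4$ and put $\rho=1-h\alpha/2$. For $\zeta\in\mathcal H$, the map
$$
Y\mapsto Y-h\,\Pi_1\nabla\mathbf U_t(Y)
$$
preserves $\zeta+\mathcal B$. It is $\rho$-Lipschitz there, since $1-2h\alpha+h^2\beta^2\le1-h\alpha\le\rho^2$. Let $T\zeta$ be its fixed point, that is, the unique $Y\in\zeta+\mathcal B$ with $\Pi_1\nabla\mathbf U_t(Y)=0$. Let $T_J\zeta$ be its $J$th iterate starting from $\zeta$, and put
$$
g(\zeta)=\Pi_0\nabla\mathbf U_t(T\zeta).
$$

Note that $T0=0$ and $\Pi_0T\zeta=\zeta$, so $\|\zeta-\zeta'\|\le\|T\zeta-T\zeta'\|$. Repeating the calculation in Eq. (6) in the Hilbert space gives
$$
\|T\zeta-T\zeta'\|\le\kappa\|\zeta-\zeta'\|,\qquad\langle g(\zeta)-g(\zeta'),\zeta-\zeta'\rangle\ge\alpha\|\zeta-\zeta'\|^2.
$$
In particular, $g$ is $\beta\kappa$-Lipschitz. Since $h\beta^2\kappa^2\le\alpha$, the map $\zeta\mapsto\zeta-hg(\zeta)$ is $\rho$-Lipschitz on $\mathcal H$. Moreover,
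$$
\|T_J\zeta-T\zeta\|\le\rho^J\|\Pi_1T\zeta\|\le\kappa\rho^J\|\zeta\|. \tag{10}
$$

Now set $\zeta_s=X_s-\mathbb EX_s\in\mathcal H$. The vector $y(u^*+X_s)$ lies in $\zeta_s+\mathcal B$ and has the law of $Y_t$. By Eq. (7), it equals $T\zeta_s$, and $g(\zeta_s)=P_H\nabla W(u^*+X_s)$. The Langevin equation thus becomes
$$
d\zeta_s=-g(\zeta_s)\,ds+\sqrt2\,P_H\,dw_s. \tag{11}
$$
By Eq. (8), $\|\zeta_s\|$ and $\|g(\zeta_s)\|$ are at most $C\sqrt n$. Hence $\|\zeta_s-\zeta_{s'}\|\le C\sqrt{hn}$ whenever $|s-s'|\le h$.

#### B.4 Discretization

Choose integers $J$ and $K$, depending only on $\alpha,\beta,h$, such that
$$
\beta\kappa\rho^J\le\min(\alpha/4,\sqrt h),\qquad(1-h\alpha/4)^K\le\sqrt h.
$$
The vectors $\xi_j=(w_{jh}-w_{(j-1)h})/\sqrt h$ are independent standard Gaussians. Define $\hat\zeta_0=0$ and
$$
\hat\zeta_{j+1}=\hat\zeta_j-h\,\Pi_0\nabla\mathbf U_t(T_J\hat\zeta_j)+\sqrt{2h}\,\Pi_0\xi_{j+1},\qquad\hat Y_t=T_J\hat\zeta_K.
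$$
This computation uses only the operations in Definition 2.

Subtracting Eq. (11), we obtain
$$
\begin{aligned}
\hat\zeta_{j+1}-\zeta_{(j+1)h}={}&\big[\hat\zeta_j-hg(\hat\zeta_j)\big]-\big[\zeta_{jh}-hg(\zeta_{jh})\big]\\
&+h\big[g(\hat\zeta_j)-\Pi_0\nabla\mathbf U_t(T_J\hat\zeta_j)\big]+\int_{jh}^{(j+1)h}\big[g(\zeta_s)-g(\zeta_{jh})\big]\,ds.
\end{aligned}
$$
With $e_j=\|\hat\zeta_j-\zeta_{jh}\|$, Eq. (10) therefore gives
$$
e_{j+1}\le\rho e_j+h\beta\kappa\rho^J(e_j+C\sqrt n)+Ch^{3/2}\sqrt n\le(1-h\alpha/4)\,e_j+Ch^{3/2}\sqrt n.
$$
Since $e_0\le C\sqrt n$, it follows that $e_K\le C\sqrt{hn}$. A further use of Eq. (10) shows that $\|\hat Y_t-T\zeta_{Kh}\|\le C\sqrt{hn}$. By Eqs. (5) and (8),
$$
|\mathbb ED(\hat Y_t)-m(t)|\le C\sqrt h\,n.
$$

Run this computation for $t=t_1,\dots,t_N$, and substitute $\mathbb ED(\hat Y_{t_j})$ for $m(t_j)$ in Eq. (9). The result is a scheme with error at most $C(N^{-1}+\sqrt h)n$. Taking $N$ large and $h$ small completes the proof. ∎

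### C Proof of Proposition 3

Run the scheme on $(Q_1,Q_2)$ and on $(Q_1',Q_2')$ with the same Gaussian inputs, and mark the vectors of the second run with primes. Put $\delta=\sum_r\|Q_r-Q_r'\|_{\mathrm{HS}}$. Here $C$ depends only on the scheme and on $U$.

By induction on the instructions, each vector $Y$ in either run is a $C$-Lipschitz function of the Gaussian inputs and satisfies $\|Y\|\le C\sqrt n$. This uses only that $\nabla\mathbf U$ is Lipschitz, that $\nabla\mathbf U(0)=0$, and that the matrices are contractions.

The Gaussian Poincaré inequality states that a $C$-Lipschitz real function of a standard Gaussian vector has variance at most $C^2$. Applying it to $\langle v,Y\rangle$ for unit vectors $v$ gives $\operatorname{Cov}(Y)\preceq C^2I$. Consequently,
$$
\|(Q_r-Q_r')(Y-\mathbb EY)\|^2=\operatorname{tr}\big[(Q_r-Q_r')\operatorname{Cov}(Y)(Q_r-Q_r')^{\mathsf T}\big]\le C^2\delta^2.
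$$
It follows that
$$
\|Q_r(Y-\mathbb EY)-Q_r'(Y'-\mathbb EY')\|\le C\delta+\|Y-Y'\|.
$$
The other three operations are Lipschitz in $\|\cdot\|$. A second induction thus gives $\|Y-Y'\|\le C\delta$ for every vector produced.

Both $\mathbf U$ and $|\cdot|^2$ satisfy a bound of the form (5). By the Cauchy–Schwarz inequality, each expectation in Eq. (2) therefore changes by at most $C\sqrt n\,\delta$. The trace changes by at most $\sqrt{kn}\,\delta$. ∎

### D Proofs of Theorems 1 and 2

Finiteness of $F_V$ follows from Appendices A and B.1. Combine the three propositions, and use $C\sqrt n\,\delta\le\varepsilon n+C^2\delta^2/(4\varepsilon)$. After renaming $\varepsilon$, we find that for every $\varepsilon>0$ there are a scheme and constants $c,C$ such that
$$
|F_V(Z,B)-cn-\Phi(Q_1,Q_2)|\le\varepsilon n+C\big(\|Q_1-P_Z\|_{\mathrm{HS}}^2+\|Q_2-P_B\|_{\mathrm{HS}}^2\big) \tag{12}
$$
for all $n$, all nested pairs and all contractions $Q_1,Q_2$.

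Theorem 1 follows by applying Eq. (12) to both $(Z,B)$ and $(Z',B')$, with $(Q_1,Q_2)=(P_Z,P_B)$.

For Theorem 2 we use the following argument of Lück (1994). Let $A$ be one of the two matrices of a $\Delta$-sparse pair. The eigenvalues of $A^{\mathsf T}A$ lie in $[0,\Delta^2]$. The product of the nonzero ones is, up to sign, a coefficient of an integer characteristic polynomial, so it is at least one. Hence, for $\theta\in(0,1)$, at most $2kn\log\Delta/\log(1/\theta)$ eigenvalues lie in $(0,\theta]$.

The matrix $S=(I-A^{\mathsf T}A/\Delta^2)^\ell$ therefore satisfies $0\preceq S\preceq I$ and
$$
\|S-P_{\ker A}\|_{\mathrm{HS}}^2\le kn\Big[\frac{2\log\Delta}{\log(1/\theta)}+\Big(1-\frac\theta{\Delta^2}\Big)^{2\ell}\Big].
$$
Use $S$ to approximate the projection onto a kernel, and $I-S$ to approximate the projection onto a row space. Choose $\theta$ small and then $\ell$ large, depending only on $V,\Delta,\varepsilon$. This gives contractions $Q_1,Q_2$ for which the right side of Eq. (12) is at most $2\varepsilon n$.

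Each $Q_r$ connects only sites within distance $2\ell$ in the incidence graph. Its entries in the rows of a given site are determined by a ball of bounded radius about that site. The other operations in the scheme act site by site.

By induction on the instructions, there is thus a radius $R$, independent of $n$, with the following property. For every vector $Y$ produced, $Y_i$ is a function of the Gaussian inputs within distance $R$ of $i$, and this function is determined by the labelled ball. In particular, the law of $Y_i$ depends only on $N_R(i)$. The diagonal entries of $Q_1-Q_2$ at site $i$ also depend only on $N_R(i)$.

By Eq. (2), $cn+\Phi(Q_1,Q_2)$ has the form $\sum_i\varphi(N_R(i))$. Replacing $\varepsilon$ by $\varepsilon/2$ proves Theorem 2. ∎

### E Proofs of the Corollaries

#### E.1 Proof of Corollary 1

Orient the edges of $G$ and take them as the sites. Let $\partial$ be the vertex–edge incidence matrix and put $\mathcal C=\ker\partial$. Then $\mathcal C^\perp$ is the space of gradients, and it has dimension $r=r(G)$.

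We use the following standard facts (Bacher, de la Harpe and Nagnibeda, 1997). The lattices $\mathcal C\cap\mathbb Z^E$ and $\mathcal C^\perp\cap\mathbb Z^E$ both have covolume $\sqrt\tau$. The lattice $P_{\mathcal C^\perp}\mathbb Z^E$ is dual to the latter and has covolume $1/\sqrt\tau$. The map $\partial$ takes it isomorphically onto $\partial\mathbb Z^E$.

We claim that
$$
\begin{aligned}
\log\tau&=2F_{\chi_{1/2}}(\mathbb R^E,\mathcal C),&\qquad\log\Xi_V&=F_V(\mathcal C^\perp\otimes\mathbb R^k,0)-\tfrac k2\log\tau,\\
\log\mathrm{Fl}&=F_{\chi_1}(\mathcal C,0)-\tfrac12\log\tau,&\log\mathrm{SE}&=F_{|\cdot|}(\mathbb R^E,\mathcal C)+\tfrac12\log\tau.
\end{aligned} \tag{13}
$$

For the first identity, the projection of the unit cube onto $\mathcal C^\perp$ is a zonotope. Its volume is the sum of the volumes of the parallelepipeds spanned by $r$ linearly independent generators. These correspond to the maximal spanning forests, and each is a fundamental domain of $P_{\mathcal C^\perp}\mathbb Z^E$. The total volume is thus $\tau/\sqrt\tau$.

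The identities for $\Xi_V$ and $\mathrm{Fl}$ are changes of lattice normalization. For the last identity, let $K$ be the projection of the $\ell^1$ unit ball onto $\mathcal C^\perp$. The integral in Eq. (1) equals $r!\operatorname{vol}K$, and $\partial$ maps $K$ onto the symmetric edge polytope. This proves the claim.

Let $F(G)$ be any one of the four free energies in Eq. (13). It suffices to show that $F(G_j)/|G_j|$ converges. All the potentials are even, so $F(G)$ does not depend on the orientation.

Fix $\varepsilon>0$. Let $E_\Delta$ be the set of edges that meet a vertex of degree greater than $\Delta$. Form $G^\Delta$ by detaching each of these edges and making it a separate component. The circulations of $G^\Delta$ are the circulations of $G$ that vanish on $E_\Delta$, a subspace of codimension at most $|E_\Delta|$. Theorem 1 gives
$$
|F(G)-F(G^\Delta)|\le\varepsilon|E|+Ck|E_\Delta|,
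$$
with $C$ independent of $\Delta$. By uniform integrability, $|E(G_j)|/|G_j|$ is bounded, and we can choose $\Delta$ so that the last term is at most $\varepsilon|G_j|$ for all $j$.

The pair associated with $G^\Delta$ is $\Delta$-sparse. Apply Theorem 2 to every orientation and average the results. We obtain
$$
\Big|F(G^\Delta)-\sum_{e\in E}\psi(e)\Big|\le\varepsilon|E|,
$$
where $\psi(e)$ is a bounded function of a neighborhood of $e$ in $G$ of fixed radius.

Now $\sum_e\psi(e)=\frac12\sum_x\sum_{e\ni x}\psi(e)$. The inner sum is a local function of the vertex $x$, bounded by a constant times its degree. Its average over the vertices of $G_j$ converges, by local convergence and uniform integrability.

Since $\varepsilon$ was arbitrary, $F(G_j)/|G_j|$ converges to a finite limit. Interlacing two sequences with the same local limit shows that the value depends only on that limit. ∎

#### E.2 Proof of Corollary 2

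In both models, the neighborhood frequencies converge in probability to those of a fixed random rooted tree. The average degree converges in probability to the mean degree of its root. Every subsequence therefore has a further subsequence that, almost surely, converges locally and has uniformly integrable degrees. By Corollary 1, $N^{-1}\log\Xi_{\chi_1}$ converges in probability to a constant.

Local convergence also gives the convergence of $r(G)/N$, since the number of components is the sum over vertices of the reciprocal of the component size. The limit is positive, because $r(G)$ is at least half the number of non-isolated vertices. The result follows by taking the ratio. ∎

#### E.3 Proof of Corollary 3

Take the $q$-simplices of $X_j$ as sites, with orientations lifted from $X$. Put $Z=\ker\partial_q$ and $B=\operatorname{im}\partial_{q+1}$. This pair is $\Delta$-sparse for a $\Delta$ that depends only on $X$, and $H$ is the space of harmonic cycles.

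With $V(t)=|t|^p$, or $V=\chi_1$ when $p=\infty$, integration in polar coordinates gives
$$
e^{F_V(Z,B)}=\Gamma(1+b_j/p)\operatorname{vol}K_j.
$$
For fixed $R$ and all large $j$, the radius-$R$ neighborhood of each site agrees with that of its lifts in the universal cover of $X$. The sum in Theorem 2, divided by $[\pi:\pi_j]$, is then a constant that depends neither on $j$ nor on the tower. Letting $\varepsilon\to0$ proves the corollary. ∎

## References

R. Bacher, P. de la Harpe and T. Nagnibeda. The lattice of integral flows and the lattice of integral cuts on a finite graph. *Bulletin de la Société Mathématique de France*, 125, 1997.

I. Benjamini and O. Schramm. Recurrence of distributional limits of finite planar graphs. *Electronic Journal of Probability*, 6, 2001.

R. Biswas, W.-K. Chen and A. Sen. Free energy of a diluted spin glass model with quadratic Hamiltonian. *Annals of Probability*, 51, 2023.

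B. Bollobás. The independence ratio of regular graphs. *Proceedings of the American Mathematical Society*, 83, 1981.

C. Borgs, J. Chayes, J. Kahn and L. Lovász. Left and right convergence of graphs with bounded degree. *Random Structures & Algorithms*, 42, 2013.

B. Braun, K. Bruegge and M. Kahle. Facets of random symmetric edge polytopes, degree sequences, and clustering. arXiv:2204.07239, 2022.

A. Dalalyan and A. Karagulyan. User-friendly guarantees for the Langevin Monte Carlo with inaccurate gradient. *Stochastic Processes and their Applications*, 129, 2019.

T. Funaki and H. Spohn. Motion by mean curvature from the Ginzburg–Landau $\nabla\phi$ interface model. *Communications in Mathematical Physics*, 185, 1997.

D. Gamarnik and K. Ramanan. Uniqueness of Gibbs measures for continuous hardcore models. *Annals of Probability*, 47, 2019.

D. Jekel. An elementary approach to free entropy theory for convex potentials. *Analysis & PDE*, 13, 2020.

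S. Korsky. Lipschitz functions on sparse graphs II. arXiv:2605.25515, 2026.

S. Korsky, T. Saffat and D. Aiylam. Lipschitz functions on sparse graphs. arXiv:2401.07223, 2024.

W. Lück. Approximating $L^2$-invariants by their finite-dimensional analogues. *Geometric and Functional Analysis*, 4, 1994.

W. Lück. Approximating $L^2$-invariants by their classical counterparts. *EMS Surveys in Mathematical Sciences*, 3, 2016.

R. Lyons. Asymptotic enumeration of spanning trees. *Combinatorics, Probability and Computing*, 14, 2005.

A. Mészáros. Limiting entropy of determinantal processes. *Annals of Probability*, 48, 2020.

A. Montanari and M. Ren. Free energy of Ising models under a spectral condition. arXiv:2608.06500, 2026.

G. Pisier. *The Volume of Convex Bodies and Banach Space Geometry*. Cambridge University Press, 1989.

A. Prékopa. On logarithmic concave measures and functions. *Acta Scientiarum Mathematicarum*, 34, 1973.

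S. Sheffield. Random surfaces. *Astérisque*, 304, 2005.
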